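# A Near-Linear Time Parameterized Approximation Algorithm for Directed Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Directed Treewidth problem one is given a digraph $D$ with $n$ vertices and $m$ arcs, together with an integer $k$, and seeks an arboreal decomposition of width at most $k$. Johnson, Robertson, Seymour and Thomas [JCTB 2001] gave a constant-factor approximation in time $n^{O(k)}$. Campos, Lopes, Maia and Sau [SIDMA 2022] improved the running time to $2^{O(k\log k)}n^{O(1)}$. Both algorithms need at least quadratic time in the worst case. We give a randomized algorithm that runs in time $2^{O(k)}(n+m)\log^5 n$ and either outputs a decomposition of width $O(k)$ or reports that the directed treewidth exceeds $k$.

We find balanced separations with the separator chains of Lokshtanov, Ramanujan and Saurabh. To keep the width independent of $n$, we replace everything outside a subproblem by a matrix of low rank, and show how to recover minimum separators of the discarded part. As an application, we obtain near-linear time approximation algorithms for cycle packing and feedback set problems on digraphs of bounded directed treewidth.

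## 1 Introduction

Width parameters are among the basic tools of graph algorithms, and an algorithm that uses one usually begins by computing a decomposition. For digraphs, the central parameter is the *directed treewidth* $\mathrm{dtw}(D)$ of Johnson, Robertson, Seymour and Thomas [11]. It is the subject of the directed grid theorem [12], and many linkage and subgraph problems become polynomial-time solvable when it is bounded [11, 19]. We study the following problem.

> **Directed Treewidth Approximation**
>
> *Instance:* A digraph $D$ with $n$ vertices and $m$ arcs, and an integer $k\ge 0$.
>
> *Parameter:* $k$.
>
> *Task:* Output an arboreal decomposition of width $O(k+1)$, or report that $\mathrm{dtw}(D)>k$.

The paper that introduced the parameter solves this problem in time $n^{O(k)}$ [11]. Campos, Lopes, Maia and Sau [6] obtained the same width in time $2^{O(k\log k)}n^{O(1)}$. Both algorithms solve a separation problem in the whole digraph for each of up to $n$ nodes of the decomposition. To our knowledge, no near-linear time algorithm was known whose output has width bounded by any function of $k$. We give such an algorithm.

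**Theorem 1.** *There is a randomized algorithm that, given $D$ and $k$, runs in time $2^{O(k)}(n+m)\log^5 n$ and either outputs an arboreal decomposition of width at most $48k+47$ and depth $O(\log n)$, or reports that $\mathrm{dtw}(D)>k$. The output is correct with high probability.*

The decomposition is explicit, including all its guards. The dependence on $k$ is single-exponential, and the exponent of the logarithm does not depend on $k$. On the other hand, the algorithm is Monte Carlo, and its approximation ratio, which we have not optimized, is larger than that of [6, 11].

| Input | Width | Running time | Reference |
|---|---|---|---|
| undirected | $4k+O(1)$ | $2^{O(k)}n^2$ | [24] |
| undirected | $8k+O(1)$ | $2^{O(k\log k)}n\log n$ | [23] |
| undirected | $k$ | $2^{k^{O(1)}}n$ | [3] |
| undirected | $5k+4$ | $2^{O(k)}n$ | [4] |
| undirected | $2k+1$ | $2^{O(k)}n$ | [14] |
| directed | $3k+O(1)$ | $n^{O(k)}$ | [11] |
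| directed | $O(k\log^{3/2}n)$ | $n^{O(1)}$ | [13] |
| directed | $3k+O(1)$ | $2^{O(k\log k)}n^{O(1)}$ | [6] |
| directed | $48k+47$ | $2^{O(k)}(n+m)\log^5 n$ | Theorem 1 |

*Table 1: Some algorithms for treewidth and directed treewidth.*

**Dependence on the input size.** For undirected graphs, near-linear time was reached by 1992 (see Table 1). Those algorithms use the fact that a subproblem meets the rest of the graph in a few vertices, so the rest can be discarded. A directed separation blocks one direction only. Walks may leave a subproblem along arbitrarily many arcs, and the cheapest place to intercept them on their way back may lie deep inside another subproblem. Discarding the outside loses these vertices, while keeping it makes every recursive call as expensive as the first.

**Methodology.** We start from the linear-time algorithm of Lokshtanov, Ramanujan and Saurabh [18] for Directed Feedback Vertex Set. It computes a whole chain of small separators at once and inspects the point where the chain passes from light to heavy. Between consecutive minimum separators, the connectivity is strictly larger. The resulting recursion either shrinks the instance by a constant factor or reduces a parameter.

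We use such a chain to find balanced directed separations. Either some separator of the chain is balanced, or one layer carries almost all the weight, and two random terminals in that layer raise the connectivity. This alone gives a decomposition of width $O(k\log n)$. As in the undirected algorithms [4, 23], we therefore alternate between steps that shrink the subproblem and steps that shrink its guard.

The second kind of step needs the outside of the current set $C$. We summarize it by the matrix of walks that leave $C$ and return, whose rank is the size of a smallest guard. This matrix suffices to choose the next separation, but it does not name the vertices of a guard. Our main technical contribution is a data structure that recovers these vertices, spending polylogarithmic time on each discarded part.

We use several other known ideas.

- The relation between ranks and disjoint paths is due to Mason [21] and Ingleton and Piff [9]. Cheung, Lau and Leung [8] used a version of it for fast connectivity algorithms.
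- We solve linear systems by a form of nested dissection [17], and select representative arcs by tensor products, as Kratsch and Wahlström do [16].
- Lemma 5.4 adapts the branching for important separators [7, 20]. Abboud et al. [1] propagate lists of extremal cuts through acyclic digraphs.
- Brandt and Wattenhofer [5] combine random terminals with nested separators in undirected graphs, and Korhonen and Oum [15] branch on growing flats.

## 2 Preliminaries

**Digraphs.** Throughout, $D$ is the input digraph, $V$ is its vertex set, and $h=k+1$. We assume that $n\ge2$ and that $D$ has no loops or parallel arcs. We work on the word RAM. "With high probability" means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance.

For $U\subseteq V$, the sets $N^+(U)$ and $N^-(U)$ consist of the out-neighbors and in-neighbors of $U$ outside $U$. We put $\mathrm{vol}(U)=\sum_{v\in U}(1+\deg_D(v))$, where the degree counts arcs in both directions.

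We write $\kappa_G(X,Y)$ for the maximum number of vertex-disjoint $X$–$Y$ paths in a digraph $G$, and $\kappa_U$ for $\kappa_{D[U]}$. A vertex of $X\cap Y$ counts as a path. An *$X$–$Y$ separator* is a vertex set meeting all such paths, and it may intersect $X\cup Y$. By Menger's theorem, its minimum size is $\kappa_G(X,Y)$.

**Decompositions.** A *guard* of $C\subseteq V$ is a set $Z\subseteq V\setminus C$ that meets every walk that leaves $C$ and later returns to it. Equivalently, $Z$ is an $N^+(C)$–$N^-(C)$ separator in $D-C$. The minimum size of a guard is thus
$$g(C)=\kappa_{V\setminus C}\big(N^+(C),N^-(C)\big).$$

**Definition 2.1** ([11]). An *arboreal decomposition* consists of a rooted tree, a partition of $V$ into nonempty bags $B_t$ indexed by its nodes, and a guard $Z_t$ of $C_t$ for every node $t$. Here $C_t$ is the union of the bags in the subtree of $t$, and the guard of the root is empty. Let $\Gamma_t$ be the union of $B_t$, $Z_t$ and the guards of the children of $t$. The *width* is $\max_t|\Gamma_t|-1$, and $\mathrm{dtw}(D)$ is the minimum width.

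**Definition 2.2.** A *split* of $C$ is a partition $(C_1,S,C_2)$ of $C$, with empty parts allowed, such that no arc goes from $C_2$ to $C_1$. Its *sides* are $C_1$ and $C_2$, and its *order* is $|S|$.

Intersecting a split of $V$ with $C$ gives a split of $C$. The next lemma is standard.

**Lemma 2.1.** *Suppose that $\mathrm{dtw}(D)\le k$, and let $\mu$ be a nonnegative weight function on $V$. Then $V$ has a split of order at most $h$ whose sides each have weight at most $\frac34\mu(V)$.*

*Proof.* We may assume $\mu(V)=1$. In a decomposition of width at most $k$, take a deepest node $t$ with $\mu(C_t)>\frac12$, and let $S=\Gamma_t$. A strong component of $D-S$ that meets $C_c$, for a child $c$ of $t$, lies in $C_c$. Every other strong component avoids $C_t$. So all have weight at most $\frac12$.

Order the components topologically. Let the first side be the shortest prefix of weight at least $\frac14$, or all of $V\setminus S$ if there is none. Let the second side be the rest. ∎

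**Paths and ranks.** Let $\mathbb F$ be the field of rational functions over a prime field $\mathbb F_p$, with one variable for each arc of $D$. For a subgraph $G$ of $D$, let $A_G[u,v]$ be the variable of $uv$ if $uv$ is an arc of $G$, and zero otherwise. Since $\det(I-A_G)$ has constant term $1$, the matrix $T_G=(I-A_G)^{-1}$ exists. We write $A=A_D$ and $T_U=T_{D[U]}$.

**Lemma 2.2** ([9, 21]). *For all $X,Y\subseteq V(G)$, we have $\operatorname{rank}T_G[X,Y]=\kappa_G(X,Y)$.*

*Proof.* Let $|X|=|Y|$. By Jacobi's identity, $\det T_G[X,Y]\ne0$ exactly when the minor of $I-A_G$ with rows $V(G)\setminus Y$ and columns $V(G)\setminus X$ is nonzero. The nonzero terms of this minor correspond to vertex-disjoint families consisting of $|X|$ paths from $X$ to $Y$ and some cycles. Different families give different monomials. So the minor is nonzero exactly when $\kappa_G(X,Y)=|X|$. Now apply this to all square submatrices. ∎

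Given vectors indexed by vertices, the *closure* of a vertex set $Y$ consists of the vertices whose vectors are spanned by those of $Y$. A *flat* is a set equal to its closure. A *basis* of $Y$ is an independent subset with the same closure, and we always choose it greedily in a fixed vertex order.

Until Section 5.5, we count an operation in $\mathbb F$ as one step. There we substitute random values for the variables.

## 3 The algorithm for Directed Treewidth Approximation

In this section we state three subroutines and derive Theorem 1 from them. Their proofs are in Section 5. A subroutine may *give up*, but if $\mathrm{dtw}(D)\le k$ then with high probability it does not.

For $U\subseteq C$ and $O=V\setminus C$, define
$$\mathrm{in}_C(U)=\kappa_O\big(N^+(C),\,N^-(U)\cap O\big),\qquad \mathrm{out}_C(U)=\kappa_O\big(N^+(U)\cap O,\,N^-(C)\big).$$
Both quantities are monotone in $U$ and at most $g(C)$.

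**Lemma 3.1.** *Every split $(C_1,S,C_2)$ of $C$ satisfies $g(C_1)\le|S|+\mathrm{in}_C(C_1)$ and $g(C_2)\le|S|+\mathrm{out}_C(C_2)$.*

*Proof.* Consider a path from $N^+(C_1)$ to $N^-(C_1)$ in $D-C_1$ that avoids $S$. Its last vertex is not in $C_2$, so it is in $O$. The longest final segment of the path inside $O$ starts in $N^+(C)$. Hence $S$, together with any separator between $N^+(C)$ and $N^-(C_1)\cap O$ in $D[O]$, is a guard of $C_1$. The other bound is symmetric. ∎

The first subroutine shrinks the instance.

**Lemma 3.2.** *Given a nonempty set $C$, in time $2^{O(k)}\mathrm{vol}(C)\log n$ one can either give up or find a split of $C$ of order between $1$ and $h$ whose sides each have volume at most $\frac{31}{32}\mathrm{vol}(C)$.*

The second is our main lemma. It maintains a set $C$, initially $V$, under *moves*. A move deletes a nonempty set $R$ from $C$ and has one of three types.

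- In a *hub move*, $R$ is a single vertex.
- In an *early move*, no arc goes from $C\setminus R$ to $R$.
- In a *late move*, no arc goes from $R$ to $C\setminus R$.

The latest move in effect can also be undone, within the time it took.

**Lemma 3.3.** *Suppose that at all times $g(C)\le18h$ and at most $d=O(h\log n)$ moves are in effect. There is a data structure with the following operations, where $O=V\setminus C$.*

1. *Perform a move, or give up, in time $2^{O(k)}\mathrm{vol}(R)\log^4n$.*
2. *Output vectors of length at most $d$ for the vertices of $N^-(C)$, such that each $Y\subseteq N^-(C)$ has rank $\kappa_O(N^+(C),Y)$. Likewise, output vectors for $N^+(C)$, such that each $X\subseteq N^+(C)$ has rank $\kappa_O(X,N^-(C))$. This takes time $2^{O(k)}\mathrm{vol}(C)\log^2n$.*
3. *Output a guard of $C$ of size $g(C)$, in time $2^{O(k)}(\mathrm{vol}(C)\log^2n+\log^5n)$.*

The third subroutine shrinks the guard.

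**Lemma 3.4.** *Given a nonempty set $C$ with $g(C)\le16h$ and the vectors of Lemma 3.3(2), in time $2^{O(k)}\mathrm{vol}(C)\log^3n$ one can either give up or find a split $(C_1,S,C_2)$ of $C$ with*
$$1\le|S|\le2h,\qquad \mathrm{in}_C(C_1)\le13h,\qquad \mathrm{out}_C(C_2)\le13h.$$

**Description of the algorithm and correctness.** The algorithm is recursive and starts with $C=V$ at depth $0$. When a call begins, the data structure holds its set $C$. If any subroutine gives up, we report that $\mathrm{dtw}(D)>k$. A call proceeds as follows.

1. Create a node $t$, and compute a minimum guard $Z_t$ of $C$.
2. Compute a split $(C_1,S,C_2)$ of $C$, using Lemma 3.2 at even depth and Lemma 3.4 at odd depth. Set $B_t=S$.
3. Delete the vertices of $S$ by hub moves.
4. If $C_1\ne\emptyset$, delete $C_2$ by a late move, recurse on $C_1$, and undo that move.
5. If $C_2\ne\emptyset$, delete $C_1$ by an early move, recurse on $C_2$, and undo that move.
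6. Undo the hub moves.

Moves that would delete the empty set are skipped.

We claim that $g(C)\le15h$ at even depth and $g(C)\le16h$ at odd depth. At the root, $g(V)=0$. By Lemma 3.1, a child of an even node has a guard of size at most $h+15h$, and a child of an odd node has a guard of size at most $2h+13h$. This proves the claim. By the same lemma, a hub move raises $g$ by at most one. So $g\le18h$ holds throughout.

The bags are nonempty and partition $V$, so the output is an arboreal decomposition. At even depth, $|\Gamma_t|\le h+15h+2\cdot16h=48h$. At odd depth, $|\Gamma_t|\le2h+16h+2\cdot15h=48h$. The width is therefore at most $48k+47$.

There are polynomially many subroutine calls. Hence, if $\mathrm{dtw}(D)\le k$, with high probability none gives up.

**Running time analysis.** The volume falls by a factor of $\frac{31}{32}$ every two levels. So the depth is $O(\log n)$, and $O(h\log n)$ moves are in effect at any time. Apart from recursion, a call takes time
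$$2^{O(k)}\big(\mathrm{vol}(C)\log^4n+\log^5n\big).$$
There are at most $n$ calls, and the sets at any one depth are disjoint. The total is $2^{O(k)}(n+m)\log^5n$. Together with Section 5.5, this proves Theorem 1. ∎

## 4 Applications

**1. Decomposing without a given bound.** Run Theorem 1 for $k=0,1,2,\dots$ until it outputs a decomposition.

**Corollary 1.** *Let $w=\mathrm{dtw}(D)$. With high probability, an arboreal decomposition of width at most $48w+47$ and depth $O(\log n)$ can be found in time $2^{O(w)}(n+m)\log^5n$.*

**2. Packing and covering.** Let $\mathcal F$ be a family of strongly connected subgraphs of $D$. Call it *searchable* if, given $U$, in time $O(\mathrm{vol}(U))$ one can find a member inside $D[U]$ or decide that there is none. Standard searches within strong components show that the directed cycles, the directed cycles meeting a given set, and the odd directed cycles form searchable families. The packing argument below is known (see [2, 10]). Theorem 1 makes it run in near-linear time.

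**Corollary 2.** *Let $w=\mathrm{dtw}(D)$ and let $\mathcal F$ be searchable. With high probability, in time $2^{O(w)}(n+m)\log^5n$ one can find, for some $\nu$, a collection of $\nu$ vertex-disjoint members of $\mathcal F$ and a set of at most $48(w+1)\nu$ vertices that meets every member.*

*Proof.* Process the decomposition of Corollary 1 from the leaves up, starting with $Z=\emptyset$. If $D[C_t\setminus Z]$ contains a member, select it and add $\Gamma_t$ to $Z$.

We claim that once $t$ has been processed, $D[C_t\setminus Z]$ contains no member. Suppose that $\Gamma_t$ was added. A member that avoids $Z$ and meets $C_t$ must meet $C_c$ for a child $c$. It then lies in $C_c$, which is impossible by induction. This proves the claim, and shows that members selected later avoid $C_t$.

So the selected members are disjoint, and the final set $Z$ meets every member. The searches take time $O(\sum_t\mathrm{vol}(C_t))=O((n+m)\log n)$. ∎

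In particular, Directed Feedback Vertex Set, its subset version, Directed Odd Cycle Transversal, and the three corresponding packing problems have $48(w+1)$-approximations in this time. The size of the solution is unrestricted.

## 5 Proving Lemmas 3.2–3.4

### 5.1 Finding useful splits

In both lemmas of this subsection we may ignore the condition $S\ne\emptyset$. If $S$ is empty, we move any vertex of $C$ into it, which only makes the sides smaller.

*Proof of Lemma 3.2.* Build a network with a source $\sigma$, a sink $\tau$, and nodes $v^-,v^+$ for each $v\in C$. The arc $v^-v^+$ has capacity one. The arcs $v^+v^-$, and the arcs $u^+v^-$ for $uv$ in $D[C]$, have infinite capacity. Initially $\sigma$ and $\tau$ are isolated.

A *cut* is a node set $\Sigma$ with $\sigma\in\Sigma$, $\tau\notin\Sigma$, and finite outgoing capacity. It defines a split whose order is that capacity: a vertex $v$ belongs to $C_2$ if both its nodes are in $\Sigma$, to $S$ if only $v^-$ is, and to $C_1$ if neither is.

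Give each of $v^-,v^+$ the weight $\mathrm{vol}(v)/(2\,\mathrm{vol}(C))$, and give $\sigma$ and $\tau$ weight zero. Call a cut *balanced* if its weight lies in $[\frac1{32},\frac{31}{32}]$. A balanced cut of capacity at most $h$ gives the required split.

A *trial* consists of at most $h+1$ rounds. In each round, compute a maximum flow by augmenting paths, and abandon the trial if its value exceeds $h$. Otherwise, partition the nodes into layers $\Lambda_0,\dots,\Lambda_q$ using the residual network:

- $\Lambda_0$ consists of the nodes reachable from $\sigma$;
- $\Lambda_q$ consists of the nodes that reach $\tau$;
- the other layers are the remaining strong components, in reverse topological order.

The minimum cuts are exactly the sets that contain $\sigma$, omit $\tau$, and have no outgoing residual arc [22]. Hence the prefixes $\Lambda_0\cup\dots\cup\Lambda_i$, for $i<q$, form a chain of minimum cuts, and every minimum cut is a union of layers. This is the chain of [18, Section 5.2].

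If one of these prefixes is balanced, return it. Otherwise, draw two nodes $x,y$ independently according to weight, add arcs $\sigma x$ and $y\tau$ of infinite capacity, and begin the next round.

Suppose that $\mathrm{dtw}(D)\le k$. Apply Lemma 2.1 with $\mu=\mathrm{vol}$ on $C$ and $\mu=0$ elsewhere. It gives a split $(C_1^*,S^*,C_2^*)$ of $C$ whose cut $\Sigma^*$ has capacity at most $h$ and weight
$$\frac12+\frac{\mathrm{vol}(C_2^*)-\mathrm{vol}(C_1^*)}{2\,\mathrm{vol}(C)}\in\Big[\frac18,\frac78\Big].$$

Consider a round in which $\Sigma^*$ is still a cut and no prefix is balanced. Then some layer has weight greater than $\frac{15}{16}$. Its parts inside and outside $\Sigma^*$ each have weight greater than $\frac1{16}$. With probability at least $\frac1{256}$, the node $x$ lies in the first part and $y$ in the second. In that case $\Sigma^*$ remains a cut, but no former minimum cut does, so the flow value rises.

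This can happen at most $h$ times. Thus a trial succeeds with probability at least $256^{-h}$. It takes time $O(h^2\mathrm{vol}(C))$, and we give up after $2^{O(k)}\log n$ trials. ∎

*Proof of Lemma 3.4.* Let $O=V\setminus C$. A trial maintains independent sets $Y\subseteq N^-(C)$ and $X\subseteq N^+(C)$, both initially empty. In each round, compute the following sets:

- $P$, the vertices of $C$ with an in-neighbor in $O$ outside the closure of $Y$;
- $Q$, the vertices of $C$ with an out-neighbor in $O$ outside the closure of $X$.

**Case 1:** $\kappa_C(P,Q)<2h$. Let $S$ be a minimum $P$–$Q$ separator in $D[C]$. Let $C_2$ be the set reachable from $P\setminus S$ in $D[C]-S$, and let $C_1$ be the rest of $C\setminus S$. Return this split. Since $C_1\cap P=C_2\cap Q=\emptyset$, we have $\mathrm{in}_C(C_1)\le|Y|$ and $\mathrm{out}_C(C_2)\le|X|$.

**Case 2:** $\kappa_C(P,Q)\ge2h$. Find $2h$ disjoint $P$–$Q$ paths, choose one uniformly at random, and toss a coin. On heads, add to $Y$ an in-neighbor of its first vertex that lies in $O$ outside the closure of $Y$. On tails, add to $X$ an out-neighbor of its last vertex that lies in $O$ outside the closure of $X$. Abandon the trial if $|X|$ or $|Y|$ exceeds $13h$.

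Every returned split has the required properties. Now suppose that $\mathrm{dtw}(D)\le k$, and let $W$ be a minimum guard of $C$. Lemma 2.1 gives a split $(V_1,S^*,V_2)$ of $V$ with $|S^*|\le h$ and $|W\cap V_i|\le12h$ for $i=1,2$. Put $C_i^*=C\cap V_i$.

A path in $D[O]$ from $N^+(C)$ to $N^-(C_1^*)$ meets $W$. If it avoids $S^*$, it lies entirely in $V_1$. Hence
$$\mathrm{in}_C(C_1^*)\le|S^*|+|W\cap V_1|\le13h,$$
and symmetrically $\mathrm{out}_C(C_2^*)\le13h$.

Call the trial *consistent* while $Y\subseteq N^-(C_1^*)$ and $X\subseteq N^+(C_2^*)$. By independence, a consistent trial has $|X|,|Y|\le13h$. In Case 2, the chosen path avoids $S^*$ with probability at least $\frac12$. Such a path starts in $C_1^*$ or ends in $C_2^*$. So consistency is preserved with probability at least $\frac14$.

This can happen at most $26h$ times, so a trial succeeds with probability at least $4^{-26h}$. It takes time $h^{O(1)}d^2\mathrm{vol}(C)$, and we give up after $2^{O(k)}\log n$ trials. ∎

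### 5.2 Setting up the linear summary

We turn to Lemma 3.3. We begin with the relation between flats and separators.

**Lemma 5.1.** *Let $G$ be a subgraph of $D$ and $X\subseteq V(G)$. Give each vertex $v$ the column vector $T_G[X,v]$.*

1. *If every $X$–$v$ path meets a set $B$, then $v$ is in the closure of $B$.*
2. *For a flat $F$, let $\partial F$ consist of the vertices of $F$ that belong to $X$ or have an in-neighbor outside $F$. Every $X$–$F$ path meets $\partial F$, and $|\partial F|=\operatorname{rank}F$.*

*Proof.* For (1), every $X$–$B$ separator also separates $X$ from $v$. By Lemma 2.2, adding $v$ to $B$ does not raise the rank.

For (2), the first vertex in $F$ of any $X$–$F$ path is in $\partial F$. Let $Z$ be a minimum $X$–$F$ separator, so $|Z|=\operatorname{rank}F$. Adding any $u\notin F$ to $F$ raises the rank, so some $X$–$u$ path avoids $Z$. Every vertex of $\partial F\setminus Z$ would therefore be reachable from $X$ in $G-Z$, which is impossible. Thus $\partial F\subseteq Z$. Since $\partial F$ is a separator, equality follows. ∎

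Let $H$, $E$ and $L$ be the vertices deleted by the hub, early and late moves in effect. We call $(E,C,L,H)$ the *state*, and put $O=E\cup L\cup H$. We have $|H|\le d$. The definition of the moves gives the following invariant:
$$\text{no arc goes from } C\cup L \text{ to } E, \text{ and no arc goes from } L \text{ to } C. \tag{1}$$
In particular, $N^-(C)\subseteq E\cup H$ and $N^+(C)\subseteq L\cup H$.

We store column vectors $a_v\in\mathbb F^H$ for $v\in E\cup H$, and $b_v\in\mathbb F^H$ for $v\in L\cup H$. For $s\in H$, both $a_s$ and $b_s$ are the unit vector of $s$. The others are the unique solutions of
$$a_v=\sum_{u\in N^-(v)}A[u,v]\,a_u\quad(v\in E),\qquad b_v=\sum_{u\in N^+(v)}A[v,u]\,b_u\quad(v\in L). \tag{2}$$
Let the *in-graph* $D_{\rm in}$ be $D[E\cup H]$ with all arcs into $H$ deleted. Then $a_v=T_{D_{\rm in}}[H,v]$, so Lemma 5.1 applies to these vectors.

We also store
$$\Phi=\sum_{u\in E\cup H}\ \sum_{x\in L\cup H}A[u,x]\,a_ub_x^{\mathsf T}\qquad\text{and}\qquad\Psi=(I-\Phi)^{-1}.$$

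**Lemma 5.2.** *The matrix $\Psi$ exists, and $T_O[x,y]=b_x^{\mathsf T}\Psi a_y$ for all $x\in L\cup H$ and $y\in E\cup H$.*

*Proof.* Let $U=E\cup L$. By (1),
$$T_U=\begin{pmatrix}T_E&T_EA[E,L]T_L\\0&T_L\end{pmatrix}.$$
For $y\in E$, column $y$ of $A[H,U]T_U$ is $a_y$. For $x\in L$, row $x$ of $T_UA[U,H]$ is $b_x^{\mathsf T}$. Expanding the blocks gives
$$\Phi=A[H,H]+A[H,U]\,T_U\,A[U,H].$$
Thus $I-\Phi$ is the Schur complement of $I-A[U,U]$ in $I-A[O,O]$, and it is invertible. The formula follows from block inversion, because $T_U[L,E]=0$. ∎

This gives operation (2) of Lemma 3.3. Choose a basis $X_0$ of $N^+(C)$ with respect to the $b$-vectors, and assign to $y\in N^-(C)$ the vector $(b_x^{\mathsf T}\Psi a_y)_{x\in X_0}$. By Lemmas 2.2 and 5.2, the ranks are as required. The vectors for $N^+(C)$ are symmetric. The time is $O(d^2\mathrm{vol}(C))$.

To perform an early or late move, we first compute a *dissection* of $R$. We split $R$ by Lemma 3.2 and recurse on both sides until they are empty. The dissection has depth $O(\log n)$ and costs $2^{O(k)}\mathrm{vol}(R)\log^2n$ time. This is the only place where the data structure may give up.

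**Lemma 5.3.** *After a move, the stored vectors and matrices can be updated in time $2^{O(k)}\mathrm{vol}(R)\log^3n$.*

*Proof.* By (1) and (2), existing vectors do not change, except that a hub move gives them a new coordinate equal to zero.

Consider an early move; late moves are symmetric. By (2), the new $a$-vectors are obtained by computing $cT_R$ for at most $d$ known row vectors $c$. We show recursively how to multiply $r$ row vectors by $T_U$, where $U$ is a set of the dissection with split $(U_1,S,U_2)$.

Let $U'=U_1\cup U_2$. The matrix $I-A[U',U']$ is block triangular. So we can multiply by $T_{U'}$ using one call for $U_1$, a pass over the arcs from $U_1$ to $U_2$, and one call for $U_2$. Do this simultaneously for the restrictions $c_{U'}$ of the $r$ given vectors and for the $|S|$ rows of $A[S,U']$. The desired vector $z=cT_U$ satisfies
$$z_{U'}=c_{U'}T_{U'}+z_SA[S,U']T_{U'},\qquad z_S=c_S+z_{U'}A[U',S]+z_SA[S,S].$$
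Substitution leaves a nonsingular system in the $|S|\le h$ unknowns $z_S$.

The work outside the two calls is $O(h^2(r+h)\mathrm{vol}(U))$. The number of vectors grows by at most $h$ per level, so it stays $O(h\log n)$. The total is $h^{O(1)}\mathrm{vol}(R)\log^2n$.

For every type of move, the new terms of $\Phi$ come from arcs incident with $R$. Adding them and recomputing $\Psi$ takes time $O(d^2\mathrm{vol}(R)+d^3)$. ∎

### 5.3 Preprocessing a discarded part

Fix an early move from $(E,C,L,H)$ to $(E',C',L,H)$, where $E'=E\cup R$ and $C'=C\setminus R$. Put $O'=O\cup R$ and $K=18h$. Late moves are treated in the same way with all arcs reversed. We store two objects with the move.

**Representative arcs.** A *cross arc* is an arc $ux$ with $u\in R$ and $x\in O$. Its head lies in $N^+(C)\subseteq L\cup H$. Choose a set $\mathcal B$ of at most $d^2$ cross arcs whose tensors $a_u\otimes b_x$ span the tensors of all cross arcs. Gaussian elimination does this in time $O(d^4\mathrm{vol}(R))$.

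**Observation 5.1.** *Let $\mathcal U,\mathcal W$ be subspaces of $\mathbb F^H$. If every $ux\in\mathcal B$ satisfies $a_u\in\mathcal U$ or $b_x\in\mathcal W$, then so does every cross arc.*

*Proof.* The condition says exactly that $a_u\otimes b_x$ maps to zero in $(\mathbb F^H/\mathcal U)\otimes(\mathbb F^H/\mathcal W)$, and this map is linear. ∎

**Lists of certificates.** Let $M$ be the matroid on $R\cup N^-(C)$ given by the vectors $T_{O'}[N^+(C),v]$. As in operation (2), we compute equivalent vectors of length at most $d$, in time $O(d^2)$ each. This requires a basis of $N^+(C)$. Only the vectors of $R\cup N^-(R)$ are used during preprocessing.

The basis can be obtained without scanning $C$. To see this, note that on these columns it suffices to know the span of the $b$-vectors of $N^+(C)$. We therefore maintain the vectors $b_x$ of the arcs leaving $C$ in a balanced binary tree indexed by the arcs of $D$, storing at each node a basis of the leaves below it. A leaf changes only when an endpoint of its arc is deleted. Each change costs $O(d^3\log n)$, so every move can update this tree, and the symmetric one for $N^-(C)$, in time $2^{O(k)}\mathrm{vol}(R)\log^4 n$.

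Every path in $D[O']$ from $N^+(C)$ to $R\cup N^-(C)$ has an initial segment in $O$ that ends in $N^-(C)$. Hence $M$ has rank at most $g(C)\le K$.

All in-neighbors of vertices of $R$ belong to the ground set of $M$. A *gate* of a flat $F$ of $M$ is a vertex of $F\cap R$ with an in-neighbor outside $F$. Apply Lemma 5.1(2) in $D[O']$ to the closure of $F$ there. It shows that $F$ has at most $K$ gates. We store a basis in $M$ of $N^-(z)$ for each $z\in R$. Whether $z$ is a gate of $F$ can then be decided by $K+1$ membership tests in $F$.

**Definition 5.1.** Let $F$ be a flat of $M$ and $v\in F$. A *certificate* for $(v,F)$ is a set $J\subseteq F$ such that

- $|J|\le d$,
- every vertex of $J\cap R$ is a gate of $F$, and
- $a_v\in\operatorname{span}\{a_u:u\in J\}$.

Note that two families of vectors occur here. Flats and gates refer to $M$, while the last condition refers to the $a$-vectors.

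**Lemma 5.4.** *In time $2^{O(k)}\mathrm{vol}(R)\log^4n$ one can compute, for every $v\in R$, a list of at most $4^K$ sets with the following properties. Each set is a certificate for $v$ and some flat. For every flat $F$ containing $v$, some set in the list is a certificate for $(v,F)$.*

*Proof.* For $v\in N^-(C)$, the list containing only $\{v\}$ has these properties.

We traverse the dissection of $R$. When we reach a set $U$, lists will be known for all vertices of $N^-(U)$. If $U$ has the split $(U_1,S,U_2)$, we compute the lists of the vertices of $S$, then visit $U_1$, and then visit $U_2$. This preserves the condition, because no arc goes from $U_2$ to $U_1$.

Fix $s\in S$. We first construct a certificate $J(F)$ for one given flat $F$ containing $s$. Search backwards from $s$, stopping at gates of $F$ and at vertices outside $U$. All visited vertices lie in $F$. Let $B$ be the set of vertices at which the search stops. Every $H$–$s$ path in the new in-graph meets $B$. By Lemma 5.1(1), the $a$-vectors of $B$ span $a_s$.

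Replace each vertex of $B\setminus U$ by a certificate for it and $F$, taken from its list. Let $J(F)$ be a basis of the resulting set with respect to the $a$-vectors. It is a certificate for $(s,F)$. The construction uses $2^{O(k)}d\,\mathrm{vol}(U)$ membership and independence tests, each of cost $O(d^2)$.

To cover all flats, we branch on pairs $(F,Q)$, where $F$ is a flat and $Q\subseteq R$. We start with the closure of $\{s\}$ and $Q=\emptyset$. If $J(F)\cap R\subseteq Q$, put $J(F)$ in the list and end the branch. Otherwise choose $z\in(J(F)\cap R)\setminus Q$, and continue with both of the following pairs:

- $(F,\,Q\cup\{z\})$, provided that $|Q|<K$;
- $(F',Q)$, where $F'$ is the closure of $F\cup N^-(z)$.

Since $z$ is a gate of $F$, the flat $F'$ has larger rank than $F$. So each step increases $\operatorname{rank}F+|Q|$, which is at most $2K$. The branching tree has at most $4^K$ leaves.

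Let $F^*$ be any flat containing $s$. We follow a branch on which $F\subseteq F^*$ and $Q$ consists of gates of $F^*$. If $z$ is a gate of $F^*$, take the first option, which is available because $F^*$ has at most $K$ gates. Otherwise $N^-(z)\subseteq F^*$, and we take the second. At the end of this branch, $J(F)\subseteq F^*$ and $J(F)\cap R\subseteq Q$. Thus $J(F)$ is a certificate for $(s,F^*)$.

The time spent at $U$ is $2^{O(k)}d^3\mathrm{vol}(U)$. Summing over the $O(\log n)$ levels of the dissection proves the lemma. ∎

This completes operation (1). A move is undone by restoring the memory that it changed.

### 5.4 Proving the main lemma

It remains to implement operation (3). We solve a more general problem, which can be passed back through the moves one at a time.

**Definition 5.2.** A *query* in the state $(E,C,L,H)$ is a pair $X\subseteq N^+(C)$, $Y\subseteq N^-(C)$. Let $\langle X\rangle\subseteq L\cup H$ be the closure of $X$ under the $b$-vectors. Let $\langle Y\rangle\subseteq E\cup H$ be the closure of $Y$ under the $a$-vectors. An *answer* is an $\langle X\rangle$–$\langle Y\rangle$ separator in $D[O]$ of size at most $\kappa_O(X,Y)$.

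Replacing $X$ and $Y$ by bases changes neither the closures nor, by Lemma 5.2, the value $\kappa_O(X,Y)$. We always do this, so $|X|,|Y|\le d$. An answer to the query $(N^+(C),N^-(C))$ is a minimum guard of $C$. In the initial state, the empty set answers the only query.

**Lemma 5.5.** *Given a query $(X,Y)$ in the state after a move that deletes $R$, in time $2^{O(k)}d^4$ one can compute a set $Z_R\subseteq R$ and a query $(X_1,Y_1)$ in the state before the move, such that for every answer $Z_1$ to $(X_1,Y_1)$, the set $Z_R\cup Z_1$ is an answer to $(X,Y)$.*

*Proof.* Unprimed symbols refer to the state before the move, and primed symbols to the state after it.

**Case 1:** *The move is a hub move, with $R=\{s\}$.* During the move we store bases of $N^+(s)\cap O$ and $N^-(s)\cap O$. Put $X_0=X\setminus\{s\}$ and $Y_0=Y\setminus\{s\}$. The coordinate of $s$ is zero in all older vectors. Hence $\langle X\rangle=\langle X_0\rangle\cup(X\cap\{s\})$, and likewise for $Y$.

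Consider the following options.

| Option | Available | $Z_R$ | $X_1$ | $Y_1$ |
|---|---|---|---|---|
| (a) | always | $\{s\}$ | $X_0$ | $Y_0$ |
| (b) | if $s\notin Y$ | $\emptyset$ | $X_0\cup(N^+(s)\cap O)$ | $Y_0$ |
| (c) | if $s\notin X$ | $\emptyset$ | $X_0$ | $Y_0\cup(N^-(s)\cap O)$ |

In every available option, $Z_R\cup Z_1$ separates $\langle X\rangle$ from $\langle Y\rangle$. Indeed, a path avoiding $s$ meets $Z_1$. A path through $s$ is met at $s$ in (a), after $s$ in (b), and before $s$ in (c).

We choose an available option that minimizes $|Z_R|+\kappa_O(X_1,Y_1)$, computing these values by Lemma 5.2. Let $Z^*$ be a minimum $X$–$Y$ separator in $D[O']$. If $s\in Z^*$, option (a) has value at most $|Z^*|$. If $s$ is reachable from $X$ in $D[O']-Z^*$, option (b) is available and has value at most $|Z^*|$. In the remaining case the same holds for (c).

**Case 2:** *The move is an early move.* Give each $v\in O'$ the vector $T_{O'}[X,v]$, and let $\Delta$ be the closure of $Y$. By Lemma 5.1,
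$$|\partial\Delta|=\kappa_{O'}(X,Y). \tag{3}$$
We do not compute $\Delta$. By Lemma 5.2, after $O(d^3)$ preprocessing we can test whether a vertex of $E'\cup H$ lies in $\Delta$ in time $O(d^2)$.

No arc goes from $C'$ to $R$, so $X\subseteq N^+(C)$. Therefore $T_{O'}[X,v]$ is a projection of the vector representing $v$ in $M$. It follows that $F=\Delta\cap(R\cup N^-(C))$ is a flat of $M$. Define
$$X_1=X\cup\{x:ux\in\mathcal B,\ u\notin\Delta\},\qquad Y_0=Y\cup\{u:ux\in\mathcal B,\ u\in\Delta\}.$$
Then $X_1\subseteq N^+(C)$ and $Y_0\subseteq F$.

Take a basis of $Y_0$ with respect to the $a$-vectors. For each vertex $v$ in it, select from its list a certificate for $(v,F)$. Let $J$ be the union of these certificates, and set
$$Z_R=J\cap R,\qquad Y_1=J\setminus R.$$
The construction, including the reduction of $X_1$ and $Y_1$ to bases, uses $2^{O(k)}d^2$ tests of cost $O(d^2)$ each. Three claims establish its correctness.

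**Claim 5.1.** $|Z_R|+\kappa_O(X_1,Y_1)\le\kappa_{O'}(X,Y)$.

*Proof.* The vertices of $Z_R$ are gates of $F$, so $Z_R\subseteq\partial\Delta\cap R$. Every vertex of $X_1$ belongs to $X$ or has an in-neighbor in $O'\setminus\Delta$. Also $Y_1\subseteq\Delta$. So on any $X_1$–$Y_1$ path in $D[O]$, the first vertex in $\Delta$ belongs to $\partial\Delta\setminus R$. Thus $\kappa_O(X_1,Y_1)\le|\partial\Delta\setminus R|$, and the claim follows from (3). ∎

Let $\Omega\subseteq E'\cup H$ be the closure of $J$ under the $a$-vectors. By the definition of a certificate, $\Omega$ contains $Y_0$, and hence $\langle Y\rangle$. Let $\partial\Omega$ be as in Lemma 5.1, for the in-graph after the move with source set $H$.

**Claim 5.2.** $\partial\Omega\cap R=Z_R$ *and* $\Omega\setminus R=\langle Y_1\rangle$.

*Proof.* By Lemma 5.2, the vector $T_{O'}[X,v]$ is a linear function of $a_v$. Since $J\subseteq\Delta$, we get $\Omega\subseteq\Delta$. Each vertex of $Z_R$ has an in-neighbor outside $\Delta$, and the corresponding arc belongs to the in-graph. Hence $Z_R\subseteq\partial\Omega\cap R$.

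The in-graph has no arc from $R$ to $E\cup H$. So $\partial\Omega\setminus R$ separates $H$ from $\Omega\setminus R$ in it. Taking ranks with respect to the $a$-vectors, and using Lemmas 2.2 and 5.1, we obtain
$$\begin{aligned}
\operatorname{rank}Y_1\le\operatorname{rank}(\Omega\setminus R)&\le|\partial\Omega\setminus R|\\
&=\operatorname{rank}J-|\partial\Omega\cap R|\\
&\le\operatorname{rank}Y_1+|Z_R|-|\partial\Omega\cap R|\le\operatorname{rank}Y_1.
\end{aligned}$$
All inequalities are therefore equalities. The last gives $\partial\Omega\cap R=Z_R$, and the first gives $\Omega\setminus R=\langle Y_1\rangle$. ∎

**Claim 5.3.** *If $Z_1$ is an answer to $(X_1,Y_1)$, then $Z_R\cup Z_1$ meets every $\langle X\rangle$–$\langle Y\rangle$ path in $D[O']$.*

*Proof.* Suppose that such a path avoids $Z_R$. Truncate it at its first vertex $y$ in $\Omega$. The path starts in $L\cup H$. So if $y\in R$, then $y$ has a predecessor outside $\Omega$, and Claim 5.2 gives $y\in Z_R$, a contradiction. Hence $y\in\Omega\setminus R=\langle Y_1\rangle$.

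Let $x$ be the first vertex of the longest final segment of the truncated path inside $O$. If $x$ is the start of the path, then $x\in\langle X\rangle\subseteq\langle X_1\rangle$. Otherwise $x$ is entered by a cross arc $ux$ with $u\notin\Omega$. Every arc of $\mathcal B$ has its tail in $\Omega$ or its head in $\langle X_1\rangle$. By Observation 5.1, the same is true of $ux$. So again $x\in\langle X_1\rangle$.

The segment from $x$ to $y$ is thus an $\langle X_1\rangle$–$\langle Y_1\rangle$ path in $D[O]$, and it meets $Z_1$. ∎

Claims 5.1 and 5.3 show that $Z_R\cup Z_1$ is an answer to $(X,Y)$.

**Case 3:** *The move is a late move.* Reversing all arcs exchanges $E$ with $L$, the $a$-vectors with the $b$-vectors, and $X$ with $Y$. This reduces the case to Case 2 and completes the proof. ∎

*Proof of Lemma 3.3.* Operations (1) and (2) were given above. For operation (3), compute bases of $N^+(C)$ and $N^-(C)$ in time $O(d^2\mathrm{vol}(C))$. Apply Lemma 5.5 to the moves in effect, from the latest to the first, and output the union of the sets $Z_R$. No move has to be undone for this: older vectors are unchanged, and we keep $\Psi$ and the preprocessed data with each move.

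There are at most $d$ moves, so this takes time $2^{O(k)}d^5=2^{O(k)}\log^5n$. By induction, the output is an answer to $(N^+(C),N^-(C))$, that is, a minimum guard. ∎

### 5.5 Computing over a prime field

We now remove the assumption of unit-cost arithmetic in $\mathbb F$. Fix the random choices made in Lemmas 3.2 and 3.4. The execution over $\mathbb F$ is then determined, and it has at most $\theta=2^{O(k)}n^{O(1)}$ steps.

Field elements affect the combinatorial choices of the algorithm only through ranks of two kinds of matrices:

- submatrices of $T_O$;
- matrices whose columns are $a$-vectors, $b$-vectors, or tensors $a_u\otimes b_x$.

Write $\delta_U=\det(I-A[U,U])$. After multiplication by $\delta_O$ or by $\delta_E\delta_L$, respectively, the entries of these matrices are polynomials of degree at most $2n$. Each rank is at most $n^2$, so it is witnessed by a nonzero minor of degree at most $2n^3$.

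Collect one such minor for each rank computation. Add the polynomials $\delta_U$, where $U$ ranges over the sets of all dissections and the sets $E,L,O$ of all states. This gives $O(\theta)$ nonzero polynomials.

Substitute independent uniform elements of $\mathbb F_p$ for the variables. If none of the collected polynomials vanishes, all required inverses exist and all ranks are preserved. The algorithm over $\mathbb F_p$ then makes the same combinatorial choices and gives the same output. By the Schwartz–Zippel lemma [25], a nonzero polynomial of degree $r$ vanishes at a uniformly random point with probability at most $r/p$. So the probability of any discrepancy is $O(\theta n^3/p)$.

A prime with $O(k+\log n)$ bits therefore suffices. It can be found with high probability by random sampling, in time $(k+\log n)^{O(1)}\le2^{O(k)}n$. An operation in $\mathbb F_p$ takes $h^{O(1)}$ word operations. Finally, we stop the algorithm if it exceeds its time bound or has to invert a singular matrix. This completes the proof of Theorem 1.

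## 6 Conclusions

We have shown that directed treewidth can be approximated within a constant factor in time single-exponential in the width and near-linear in the input size. Separator chains supply the balanced splits, and a linear summary of the discarded vertices keeps the guards small and allows them to be recovered. We leave three questions open.

- Can the logarithmic factors be removed, as they can for undirected treewidth?
- Is there a deterministic algorithm with a comparable running time?
- Can the approximation ratio $3$ of [6, 11] be attained in near-linear time?
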